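# On Byzantine Broadcast Against a Strongly Adaptive Majority, without Time-Lock Puzzles

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the round complexity of Byzantine broadcast when most parties may be corrupted. A strongly adaptive adversary can look at a message, corrupt its author, and erase the copies that are still in transit. All previous sublinear-round protocols against such an adversary, with a constant fraction of the parties honest and the rest corruptible, rely on time-lock puzzles.

We show that timing assumptions are unnecessary. Suppose that channels are secure and that any constant fraction of the $n$ parties stays honest. Assuming injective one-way functions and only a plain public-key infrastructure, we obtain broadcast with error $\delta$ in $O(\log^2(n/\delta))$ rounds. With a trusted dealer, one-way functions suffice for an expected constant number of rounds. Neither protocol uses a random oracle or a common reference string. Both rest on an escrow that defers the opening of a message until it is too late to erase it. The adversary can defeat the escrow, but only a constant number of times.

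## 1 Introduction

In the Byzantine broadcast problem [15], a sender wishes to convey a bit to $n$ parties over pairwise channels. The honest parties must output the same bit, and this must be the sender's bit if the sender is honest. With signatures, Dolev and Strong [8] tolerate any number $f$ of corruptions in $f+1$ rounds, which is optimal for deterministic protocols.

Randomization reduces the number of rounds, typically by giving a special role to a few secretly chosen parties. This works even for a dishonest majority [4, 21], provided that the adversary is *weakly* adaptive, meaning that a message cannot be taken back once it is sent.

**Strongly adaptive adversaries.** A *strongly* adaptive adversary can silence each special party at the moment it reveals itself. Wan, Xiao, Devadas and Shi [20] gave the first sublinear-round protocol for a strongly adaptive majority. They wrap messages in time-lock puzzles, so that the adversary cannot read them before delivery. This requires a bound on the adversary's sequential speed relative to the length of a round. To our knowledge, it has remained open whether sublinear rounds are possible without such an assumption, under any setup (see [6] for a recent account). We answer this question affirmatively.

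### 1.1 Our Results and Techniques

Throughout, at least $h$ parties are never corrupted, and $\rho=n/h$.

Our main tool is an *escrow* (Section 3). Every party secret-shares its message among the parties it still relies on, with the threshold set just above the number of them that can be corrupted. The shares are opened later. To block a message that it has just learned, the adversary must make $h/2$ shareholders visibly withhold their shares. All honest parties then stop relying on these shareholders. Hence the escrow fails at most $2\rho$ times in an entire execution, although the honest parties need not agree on when it fails.

#### 1.1.1 Plain PKI

**Theorem** (informal Theorem 4.1). *With a plain PKI and injective one-way functions, broadcast against a strongly adaptive adversary takes $O(\rho^6\log^2(n/\delta))$ rounds.*

We run a Dolev–Strong protocol in which only the members of a secret committee may extend a chain. Without trusted setup, the parties cannot first agree on the randomness that selects the committee. We therefore let each chain carry its own short list of random seeds. Decreasing time thresholds force this list to contain an honest seed, and one honest seed suffices to bound the length of the chain.

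#### 1.1.2 Trusted Dealer

**Theorem** (informal Theorem 5.1). *With a trusted dealer and one-way functions, broadcast against a strongly adaptive adversary takes $O(\rho^3)$ rounds in expectation.*

Here the escrow delivers a coin held by a secret leader, and we combine it with the trust graphs of [21].

### 1.2 Related Work

**Weakly adaptive adversaries.** Garay et al. [11] prove a lower bound of $\Omega(\rho)$ rounds. With trusted setup, Chan, Pass and Shi [4] achieve $O(\rho\log(1/\delta))$ rounds, and Wan, Xiao, Shi and Devadas [21] achieve $O(\rho^2)$ expected rounds. Section 4 uses the committee version of Dolev–Strong from [4]. Section 5 adapts the trust graph, the TrustCast procedure and the vote certificates of [21].

**Time-lock puzzles.** The protocol of [20] takes $\rho^2\cdot\mathrm{polylog}(\lambda)$ rounds, where $\lambda$ is the security parameter. Srinivasan et al. [19] obtain expected constant rounds from batchable puzzles. Alexandru et al. [1] avoid a trusted dealer by using a uniform reference string, non-interactive zero knowledge and time-lock puzzles. The idea of agreeing only approximately on untrusted randomness comes from their work.

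Our dependence on $\rho$ is worse than that of [19, 20], and we assume secure channels (see Section 2). Cohen, Garay and Zikas [7] show that a stronger definition, which also forbids corrupting the sender based on its input, is unachievable without resource restrictions. We use the standard definition.

**Secret sharing and selection.** Sharing values before revealing them is classical with an honest majority [5, 10, 14], and eliminating parties that obstruct a computation is standard in secure computation [13]. Our choice of a short list of seeds is a variant of Feige's lightest bin [9]. Some secrecy is needed for our bounds, since a full-information adversary can force $\tilde\Omega(\sqrt n)$ rounds [2].

### 1.3 Paper's Structure

Section 2 describes the model and Section 3 constructs the escrow. Sections 4 and 5 treat the plain PKI and the trusted dealer. Section 6 lists open questions. One proof is deferred to the appendix.

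## 2 Model

There are $n=\mathrm{poly}(\lambda)$ parties, who proceed in synchronous rounds. *Time $t$* is the end of round $t$. To *multicast* is to send to all parties, including oneself.

The adversary is non-uniform and runs in polynomial time. It adaptively corrupts up to $n-h$ parties and learns their entire state, as there are no erasures. In every round it first sees the messages addressed to corrupted parties. It may then corrupt more parties, and delete or replace the messages that they sent in this round.

Let $H_t$ be the set of parties that are still honest at time $t$. A message sent in round $t$ is guaranteed to arrive by time $t$ if its sender is in $H_t$.

A protocol achieves *broadcast with error $\delta$*, where $2^{-\lambda}\le\delta<1$, if the following hold except with probability $\delta+\mathrm{negl}(\lambda)$:

- **Consistency.** All never-corrupted parties output the same bit.
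- **Validity.** If the sender is never corrupted, this bit is its input.

**Channels.** Channels are authenticated and secure: the adversary learns the content of a message only by corrupting one of its endpoints. This is a standard abstraction. A dealer can provide it by handing out one-time pads. Without a dealer, it can be obtained in constant rounds from non-committing encryption [3], at the price of a public-key assumption.

**Setup.** In the *plain PKI* model, each party generates its own public entry and posts it on a bulletin board before the protocol starts. The adversary may see the honest entries first, corrupt parties, and choose their entries arbitrarily. In the *dealer* model, a trusted dealer additionally hands out private values before the protocol starts.

**Cryptographic tools.** We use three standard tools.

- *Signatures*, which exist if one-way functions do [17].
- *Commitments* that are non-interactive, perfectly binding and computationally hiding. These follow from injective one-way functions [12].
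- *Seals.* The seals of any two strings of equal length are within statistical distance $2^{-\lambda}$. An honestly generated seal cannot be efficiently opened to a different string, even given its opening. Nothing is promised about maliciously generated seals.

Seals follow from one-way functions. To seal $x$, pick a long random string $y$, a universal one-way hash function $F$ that shortens $y$ by at least $|x|+2\lambda$ bits [16, 17], and a pairwise independent function $g$. The seal is $(F,F(y),g,g(y)\oplus x)$, and its opening is $y$. Hiding is the leftover hash lemma, and binding is the target collision resistance of $F$.

We disregard the negligible-probability events that an honestly generated seal is opened to a different string, or that a signature of the dealer or of a currently honest party is forged. All signatures are tagged with their context.

## 3 Escrow

Let $K=\lfloor2\rho\rfloor+1$. Every party $p$ keeps a set $A_p$, which initially contains all parties and is retained from one escrow to the next. In an escrow, each party $j$ has a message $x_j$, padded to a fixed public length. An escrow takes $2K+3$ rounds.

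**Deposit** (rounds $1,\dots,2K+1$). Party $j$ makes up to $K$ attempts of two rounds each.

1. Let $A=A_j$ and $\tau=|A|-h+1$. Party $j$ shares $x_j$ among $A$ using Shamir's scheme [18], so that any $\tau$ shares determine $x_j$ and any $\tau-1$ shares are uniform. It seals each share, and sends each $q\in A$ its seal together with the opening.
2. Party $q$ checks the opening and returns a *receipt*, which is its signature on the seal.

Let $B$ be the set of parties that return receipts. If $|B|\ge|A|-h/2$, the attempt is *final* and $j$ makes no more attempts. Otherwise $j$ sets $A_j=B$.

In round $2K+1$, party $j$ multicasts the *record* of its final attempt. The record consists of $\tau$ and the seals and receipts of the members of $B$.

**Opening** (two rounds).

1. Every party multicasts the openings of all seals for which it gave a receipt in this escrow. If $p$ sees a receipt of $q$ in some record, and the opening of that seal does not arrive in this round, then $p$ removes $q$ from $A_p$.
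2. Every party multicasts the openings it holds of the seals in the records it received.

A party that now holds openings of $\tau$ seals from the record of $j$ reconstructs and outputs the message of $j$.

Call $j$ a *survivor* of the escrow if it is honest at the end of the deposit. The escrow *fails* if some party that is honest at its end does not output $x_j$ for some survivor $j$.

**Lemma 3.1.** *In any sequence of consecutive escrows, the following hold.*

*(a) At time $t$ we have $H_t\subseteq A_p$ for every $p\in H_t$, and every survivor has a final attempt.*

*(b) Up to negligible statistical distance, each escrow can be run, inefficiently, so that $x_j$ is not read until $j$ is corrupted or the opening begins.*

*(c) Fewer than $K$ escrows fail.*

*Proof.* (a) An honest party returns a receipt to every honest party, and it opens every seal that it signed. So it is never removed by an honest party. A non-final attempt removes more than $h/2$ parties from $A_j$, so there are fewer than $2\rho<K$ such attempts.

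(b) Replace each honestly generated seal by a seal of zeros. When its opening is needed, sample one from the conditional distribution given the seal and the true share. Each replacement costs at most $2^{-\lambda}$ in statistical distance.

Consider an attempt of a party $j$ that is still honest. By (a), its set $A$ contains all currently honest parties, so at most $|A|-h=\tau-1$ members of $A$ are corrupted. Their shares are uniform and can be sampled on demand. The behavior of honest parties during the deposit does not depend on the values of the shares. When $j$ is corrupted or the opening begins, read $x_j$ and sample the remaining shares consistently with it.

(c) Let $D_i$ be the set of parties that lie outside $A_p$ for every $p$ that is honest at the end of escrow $i$, and let $D_0=\emptyset$. Then $D_{i-1}\subseteq D_i$, and $|D_i|\le n-h$ by (a).

Suppose that escrow $i$ fails for the survivor $j$, whose final attempt has parameters $A,B,\tau$. Let $P$ be the set of parties that are honest at the end of this escrow. All of $P$ received the record of $j$, and its seals open only to the true shares.

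An opening that reaches a member of $P$ in the first opening round reaches all of $P$ in the second. So at most $\tau-1$ seals of the record had their openings reach any member of $P$ in the first round. Consequently, every member of $P$ removed the same set of at least
$$|B|-(\tau-1)=|B|-|A|+h\ge h/2$$
members of $B$.

None of these parties is in $D_{i-1}$, because $j$ was honest at the end of escrow $i-1$ and $B$ is contained in the set $A_j$ of that time. Thus $|D_i|\ge|D_{i-1}|+h/2$. This can happen fewer than $2\rho<K$ times. ∎

## 4 Plain PKI

**Theorem 4.1.** *Assume injective one-way functions and secure channels. In the plain PKI model, there is a polynomial-time protocol for broadcast with error $\delta$ against a strongly adaptive adversary that takes $O(\rho^6\log^2(n/\delta))$ rounds.*

Let $\kappa=\lceil\ln(5nK/\delta)\rceil$. If $h<\kappa$, then $n<\rho\kappa$ and the Dolev–Strong protocol suffices. Otherwise, let $M$ be the largest power of two not exceeding $h/\kappa$, and set
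$$L=\lfloor nK/M\rfloor,\qquad m=\lceil15\rho K\kappa\rceil,\qquad R=Lm .$$
Note that $h/M\ge\kappa$ and $nK/M<2\rho K\kappa$.

### 4.1 The Protocol

**Board.** Party $v$ posts a verification key. For each $a\in[K]$, it also posts:

- a seal of a *seed* $(\beta,z)$, consisting of a uniform *bin* $\beta\in[M]$ and a uniform table $z:[n]\times[K]\to[M]$;
- for each bit $b$, a commitment to a uniform *ticket* $k(v,b,a)\in[M]$.

We call $(v,a)$ the *slot* of this seed. A seed is always sent together with the opening of its seal. Only a party that was corrupted during setup can have two different seeds for one slot.

**Seed phase.** The parties run $K$ escrows. In the $a$-th one, every party deposits its $a$-th seed.

Throughout the protocol, each party forwards the first two distinct seeds that it obtains for each slot, whether from an escrow or from another party. It does so by multicasting them in the next round.

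Let $T_0$ be the time at which the last of these escrows ends. The parties wait until time $T=T_0+2R+3$.

**Chains.** A *vote* for $b$ consists of a pair $(v,a)$, an opening of the ticket $k(v,b,a)$, and a signature of $v$ on $(b,a)$. The ticket *matches* the seed $(\beta,z)$ if $k(v,b,a)=z(v,a)$.

A *chain* for $b$ consists of the sender's signature on $b$, a bin $\beta$, a list $\Lambda$ of at most $L$ seeds, and a sequence of votes for $b$. The $i$-th vote must match the $\lceil i/m\rceil$-th seed of $\Lambda$. Votes with the same value of $\lceil i/m\rceil$ must use distinct tickets.

At time $t\ge T$, a chain is *$s$-valid for $p$* if $\Lambda$ contains every seed $\sigma$ in bin $\beta$ such that:

- $p$ obtained $\sigma$ by time $T-s$, and
- $p$ has obtained no other seed for the slot of $\sigma$ by time $t$.

**Main phase.** At time $T$, the sender considers the slots for which it has exactly one seed. There are at most $nK$ of them, so some bin contains at most $L$ of these seeds. The sender uses this bin and these seeds to form a chain for its input, with no votes, and multicasts it.

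Then stages $r=0,\dots,R$ follow. Each stage has two steps.

1. If $p$ holds a $(2r+1)$-valid chain with $r$ votes for a bit $b$ that it has not yet accepted, then it *accepts* $b$ and multicasts the chain. This takes one round.
2. For each $b$, party $v$ now fixes a $(2r+2)$-valid chain for $b$ with $r$ votes, if it holds one. The parties then run escrows $(r,1),\dots,(r,K)$.

   In escrow $(r,a)$, if $v$ has fixed a chain for $b$ and has never tested $k(v,b,a)$, it *tests* this ticket. The test succeeds if the ticket matches the $\lceil(r+1)/m\rceil$-th seed of the chain. The test is skipped if there is no such seed.

   On success, $v$ appends its vote and deposits the extended chain. Otherwise it deposits a dummy. The deposited message has one field for each bit.

Finally, a party that has accepted exactly one bit outputs that bit, and any other party outputs $0$.

### 4.2 Analysis

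We first show that validity can be passed on, at the cost of one unit in $s$.

**Lemma 4.1.** *If a chain is $s$-valid for $p\in H_{t+1}$ at time $t$, then at every time $t'\ge t+1$ it is $(s+1)$-valid for every $q\in H_{t'}$.*

*Proof.* Let $\sigma$ be a seed that $q$ requires. Then $q$ obtained $\sigma$ by time $T-s-1$ and forwarded it, so $p$ obtained it by time $T-s$. If $p$ had another seed for the same slot at time $t$, it would have forwarded a seed different from $\sigma$ by round $t+1$, and $q$ would not require $\sigma$. So $p$ required $\sigma$ as well, and $\sigma\in\Lambda$. ∎

Call a test *counted* if the tester is a survivor of the corresponding escrow. Order the counted tests by time, breaking ties by the index of the party.

**Lemma 4.2.** *Except with probability $\delta+\mathrm{negl}(\lambda)$, all of the following hold.*

*(i) For every $a$ and $\beta$, some survivor of the $a$-th seed escrow has its $a$-th seed in bin $\beta$.*

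*(ii) For every bit $b$ and every seed of a party that is honest at the end of setup, fewer than $m$ tickets for $b$ match the seed.*

*(iii) For every $b$ and $a$, if there are at least $h$ counted tests of tickets $k(\cdot,b,a)$, then one of the first $h$ succeeds.*

*Proof.* (i) Fix $a$ and $\beta$. By Lemma 3.1(b), and by treating the seals on the board as in its proof, we may assume that the $a$-th seed of a party is not read until that party is corrupted or the opening of the $a$-th escrow begins. The bins of the survivors are then independent and uniform, given the set of survivors. There are at least $h$ survivors, so they all miss $\beta$ with probability at most $(1-1/M)^h\le e^{-\kappa}$.

(ii) Fix a slot and a bit. By perfect binding, the board determines all tickets that can ever be opened, including those of corrupted parties. As long as the owner of the slot is honest, the board depends on its table $z$ only through a statistically hiding seal.

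We may therefore sample $z$ after the board is fixed. The number of matching tickets is then dominated by $\mathrm{Bin}(nK,1/M)$, whose mean is below $2\rho K\kappa\le m/e^2$. It reaches $m$ with probability at most $(e\cdot e^{-2})^m\le e^{-\kappa}$.

(iii) Fix $b$ and $a$. Let $F_i$ be the event that there are at least $i$ counted tests and the first $i$ fail. Let $F_{i,v}$ be the event that $F_{i-1}$ holds and the $i$-th counted test is made by $v$.

Modify the execution so that $v$ deposits a dummy for $b$ when it makes its test. Stop at the end of that deposit, or earlier if $v$ is corrupted. By Lemma 3.1(b), this changes only negligibly the joint distribution of three things: the indicator of $F_{i,v}$, the ticket $k(v,b,a)$, and the table entry against which the ticket is tested.

The modified execution is efficient, and it uses this ticket only through its commitment. It determines both the event $F_{i,v}$ and the table entry. By hiding,
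$$\Pr[F_{i,v}\text{ and the test succeeds}]=\Pr[F_{i,v}]/M\pm\mathrm{negl}(\lambda).$$
Summing over $v$ gives $\Pr[F_i]\le(1-1/M)\Pr[F_{i-1}]+\mathrm{negl}(\lambda)$. Hence $\Pr[F_h]\le e^{-\kappa}+\mathrm{negl}(\lambda)$.

A union bound over $KM+2nK+2K\le5nK$ events completes the proof. ∎

From now on we assume (i)–(iii).

**Lemma 4.3.** *Let $s\le2R+3$. A chain that is $s$-valid for a currently honest party has fewer than $|\Lambda|m\le R$ votes.*

*Proof.* By Lemma 3.1(c), one of the $K$ seed escrows does not fail. By (i), one of its survivors deposited a seed $\sigma$ in the bin of the chain. Every honest party obtained $\sigma$ by time $T_0\le T-s$, and no other seed for that slot can be produced. So $\sigma$ appears in $\Lambda$, say in position $i$. By (ii), fewer than $m$ tickets match $\sigma$. The chain therefore has fewer than $im$ votes. ∎

In particular, honest parties never skip a test. We can now prove the theorem.

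*Proof of Theorem 4.1.* **Validity.** The chain of an honest sender is $0$-valid for the sender at time $T$. By Lemma 4.1, all honest parties accept its bit in stage $0$. The other bit never carries the sender's signature.

**Consistency.** By Lemma 3.1(c), there is an index $a\in[K]$ such that none of the escrows $(0,a),\dots,(R,a)$ fails.

Suppose that a never-corrupted party accepts $b$ in stage $r$. Then $r<R$ by Lemma 4.3. By Lemma 4.1, every honest party fixes a chain for $b$ in this stage. Hence every survivor of escrow $(r,a)$ has tested its ticket $k(\cdot,b,a)$ in some stage up to $r$, and that test is counted.

There are at least $h$ survivors. By (iii), some party $v$ made a successful counted test in a stage $r'\le r$. Party $v$ had never signed $(b,a)$ before, so its ticket was not already in the chain. Thus $v$ deposited a well-formed chain with $r'+1$ votes, which was $(2r'+2)$-valid for $v$ when it was fixed.

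Escrow $(r',a)$ does not fail, so every never-corrupted party obtains this chain. By Lemma 4.1, it is $(2r'+3)$-valid for all of them. They all accept $b$ by stage $r'+1\le R$. Therefore all never-corrupted parties accept the same set of bits.

**Rounds.** There are $O(RK)$ escrows of $O(\rho)$ rounds each, and $O(R)$ other rounds. Since $R=O(\rho^4\kappa^2)$, the total is $O(\rho^6\kappa^2)$. ∎

## 5 Trusted Dealer

**Theorem 5.1.** *Assume one-way functions and secure channels. In the dealer model, there is a polynomial-time protocol for broadcast with error $\delta$ against a strongly adaptive adversary that takes $O(\rho^3)$ rounds in expectation.*

Let $d=\lceil3\rho\rceil$ and $E=\lceil16\rho(\rho+\ln(1/\delta))\rceil+2$. Every party, and the dealer, has a signing key. For each $e\in[E]$, the dealer independently picks a uniform party $\ell_e$ and a uniform bit $c_e$. It privately gives $\ell_e$ its signature on $(e,c_e)$. This is the *coin* of epoch $e$.

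### 5.1 The Protocol

**Trust graphs.** A party $u$ *distrusts* $v$ by signing a statement to this effect. Every party multicasts each new such statement, its own or received, in the next round. Party $p$ computes a graph $G_p$ as follows:

1. Start with the complete graph, and delete the edge $uv$ whenever $p$ knows that $u$ distrusts $v$.
2. Repeatedly delete vertices with fewer than $h-1$ neighbors.
3. Keep the connected component of $p$.

We write $G_p(t)$ for this graph after all actions of $p$ at time $t$. A *certificate* for $(e,b)$, from the viewpoint of $p$, is a set of signatures on $(e,b)$ by all current vertices of $G_p$.

**Reasons.** In epoch $e$, a *reason* for a bit $b$ has one of three ranks.

- Rank 2: a certificate for $(e-1,b)$ if $e>1$, or the sender's signature on $b$ if $e=1$.
- Rank 1: the coin of epoch $e$, if $c_e=b$.
- Rank 0: the empty string, if $b=0$.

Let $w_p(t)$ be the highest rank of a reason for the current epoch that $p$ holds at time $t$.

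**Epochs.** In round 1, the sender multicasts its signed input. Epochs $e=1,\dots,E$ follow, each with four steps. During the first two steps, every party multicasts a highest-ranked reason in every round.

1. The parties run an escrow. Party $\ell_e$ deposits the coin, and all others deposit dummies. The coin counts as held by a party, including $\ell_e$, only once it obtains the coin from the escrow or from another party.
2. The parties wait for $d$ rounds. Let $t_0$ be the time at which this step ends.
3. Every party takes a highest-ranked reason, say for $b$. It multicasts a *vote*, consisting of this reason and its signature on $(e,b)$. At each time $t_0+r$, for $r=1,\dots,d$, party $p$ does the following.
   - It regards a vote as *valid* if the attached reason is currently a reason for the voted bit from its viewpoint, and has rank at least $w_p(t_0-r)$. It forwards the first valid vote of each party in the next round.
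   - For each party $v$ from which it has no valid vote, it distrusts all its neighbors in $G_p$ whose distance from $v$ is less than $r$.
4. If $p$ has not yet output and holds a certificate for $(e,b)$, it outputs $b$. It then takes part in one more epoch and halts.

A party that has not output by the end of epoch $E$ outputs $0$.

### 5.2 Analysis

The following lemma adapts the TrustCast guarantee of [21] to our votes.

**Lemma 5.1.** *As long as no honest party has halted, the following hold.*

*(a) For every $p\in H_t$, the set $H_t$ is a clique in $G_p(t)$.*

*(b) For all $p,q\in H_{t+1}$, we have $G_q(t+1)\subseteq G_p(t)$.*

*(c) At the end of an epoch, every honest party $p$ has a valid vote from every vertex of $G_p$.*

The idea is that a party with no valid vote from $v$ after $r$ rounds is at distance more than $r$ from $v$, while the graph has diameter less than $d$. The full proof is in Appendix A.

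By (a), a certificate held by an honest party contains the signatures of all currently honest parties. Each of them votes once per epoch. So honest parties never hold certificates for both bits of the same epoch.

Call epoch $e$ *decisive* if some party outputs at its end and remains honest throughout epoch $e+1$.

**Lemma 5.2.** *If $e<E$ is the first decisive epoch, then all never-corrupted parties output the same bit by the end of epoch $e+1$.*

*Proof.* Any party that output before epoch $e$ is corrupted before it halts. So Lemma 5.1 applies through epoch $e+1$, and no never-corrupted party has output before epoch $e$.

Let $p$ make $e$ decisive by outputting $b$. Any other honest party that outputs in epoch $e$ also outputs $b$. Party $p$ multicasts its certificate in the first round of epoch $e+1$. By Lemma 5.1(b), every honest party holds a reason of rank 2 from then on.

Every valid vote of epoch $e+1$ thus carries a certificate of epoch $e$, and so is a vote for $b$. By Lemma 5.1(c), every honest party ends this epoch with a certificate for $(e+1,b)$. ∎

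For $e\ge2$, consider the parties that are honest at the start of epoch $e$. Let $b_e$ be the bit for which more of them voted in epoch $e-1$, with ties resolved to $0$. Call epoch $e$ *lucky* if $\ell_e$ is a survivor of its escrow and $c_e=b_e$. Call it *spoiled* if its escrow fails, or if at least $h$ parties are corrupted during it. By Lemma 3.1(c), at most $3\rho$ epochs are spoiled.

**Lemma 5.3.** *If epoch $e$ is lucky and not spoiled, and no earlier epoch is decisive, then $e$ is decisive.*

*Proof.* Every honest party holds the coin at time $t_0-d$, when the escrow ends. Every valid vote therefore has a reason of rank at least 1. A reason of rank 1 supports $c_e=b_e$.

Suppose that during this epoch an honest party holds a certificate for $(e-1,1-b_e)$. Then all currently honest parties voted for $1-b_e$, and there are at least $h$ of them. By the definition of $b_e$, at least $h$ parties that were honest at the start of the epoch voted for $b_e$. All of those have since been corrupted, so the epoch is spoiled, a contradiction.

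Thus all valid votes are for $b_e$. By Lemma 5.1(c), every never-corrupted party obtains a certificate and outputs. ∎

*Proof of Theorem 5.1.* If the sender is never corrupted, then in epoch 1 every honest party holds a reason of rank 2. Only the sender's input has such a reason. By Lemma 5.1(c), all honest parties output this bit, which proves validity.

It remains to bound the first decisive epoch. By Lemma 3.1(b), we may assume that the adversary learns about $(\ell_e,c_e)$ only by corrupting parties, until the opening of epoch $e$ begins. We sample the dealer's choices lazily. Draw independent uniform $J_e\in[n]$ and $\gamma_e\in\{0,1\}$ for all $e\ge 2$, and proceed as follows.

- If the $J_e$-th corruption occurs before the opening of epoch $e$, let the party corrupted then be $\ell_e$, and draw $c_e$ uniformly.
- Otherwise, when this opening begins, draw $\ell_e$ uniformly among the honest parties and set $c_e=b_e\oplus\gamma_e$.

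This gives the correct distribution. Indeed, after $i$ corruptions that missed $\ell_e$, the next one hits it with probability $1/(n-i)$. Moreover, $b_e$ is fixed before $\gamma_e$ is used.

Epoch $e$ is lucky whenever $J_e>n-h$ and $\gamma_e=0$. These events are independent, and each has probability $1/(2\rho)$. By Lemma 5.3, a decisive epoch occurs no later than the $(\lfloor3\rho\rfloor+1)$-st of them. This takes $O(\rho^2)$ epochs in expectation, and each epoch has $O(\rho)$ rounds.

Finally, the expected number of these events among epochs $2,\dots,E-1$ is at least $8(\rho+\ln(1/\delta))$. By the Chernoff bound, more than $4\rho$ of them occur except with probability $\delta$. Consistency then follows from Lemma 5.2. ∎

## 6 Discussion and Future Directions

Time-lock puzzles prevent the adversary from ever acting on a message before it is delivered. Our results show that it suffices to limit how often this can happen, and that secret sharing imposes such a limit even with a dishonest majority. Several questions remain.

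- Are expected constant rounds achievable against a strongly adaptive majority with only a plain PKI and one-way functions?
- What is the right dependence on $\rho$? With a dealer, it lies between $\Omega(\rho)$ [11] and $O(\rho^3)$.
- Our protocols broadcast one bit per setup, and each escrow sends a large polynomial number of bits. It would be useful to have a short reusable setup and lower communication.

## A Proof of Lemma 5.1

We prove by induction on $t$ that no member of $H_t$ has distrusted a member of $H_t$ by time $t$. Since $|H_t|\ge h$, this clique survives the deletion of low-degree vertices, which gives (a).

**Graphs and reasons transfer.** Assume the claim up to time $t-1$, and let $p,q\in H_t$. Let $G_p^-(t)$ be the graph of $p$ after it receives the messages of round $t$ and before it issues new distrust statements. By the induction hypothesis, $H_t$ is a clique in this graph.

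Party $p$ knows every statement that $q$ knew at time $t-1$. The pruning is monotone in the set of edges, and $p$ and $q$ lie in the same component. Therefore
$$G_p(t)\subseteq G_p^-(t)\subseteq G_q(t-1). \tag{1}$$
This gives (b). It also shows that a certificate from the viewpoint of $q$ at time $t-1$ is a certificate from the viewpoint of $p$ from time $t$ on. Since reasons are multicast in the first two steps of an epoch, during these steps
$$w_p(t)\ge w_q(t-1). \tag{2}$$

By (1) and (2), the vote of an honest party is valid for every honest party at time $t_0+1$. Similarly, a vote that is valid for $q$ at time $t_0+r$ is valid for $p$ at every later time $t_0+r'$ at which both are honest and $p$ holds it. This is because its rank is at least
$$w_q(t_0-r)\ge w_p(t_0-r-1)\ge w_p(t_0-r').$$

**Distances grow.** Suppose that $p$ has no valid vote from $v$ at time $t=t_0+r$. Then $v\ne p$, and $p$ distrusts all its neighbors within distance $r-1$ of $v$. Hence
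$$\operatorname{dist}_{G_p(t)}(p,v)>r, \tag{3}$$
where the distance to a deleted vertex is infinite.

**The induction step.** Distrust statements are issued only at times $t=t_0+r$. Suppose that $p\in H_t$ has no valid vote from $v$, and let $q\in H_t$.

If $r=1$, then $p$ can distrust only $v$ itself on account of $v$. Since honest votes are valid, $v\notin H_t$.

If $r>1$, then $q$ had no valid vote from $v$ at time $t-1$. Otherwise $q$ would have forwarded one, and it would be valid for $p$. By (3), the distance from $q$ to $v$ in $G_q(t-1)$ is at least $r$. By (1), the same holds in $G_p^-(t)$. So $p$ does not distrust $q$, and the induction is complete.

**Proof of (c).** Every vertex of $G_p$ has a closed neighborhood of size at least $h$. On a shortest path with $D$ edges, every third vertex gives a family of $\lfloor D/3\rfloor+1$ pairwise disjoint closed neighborhoods. Thus $(\lfloor D/3\rfloor+1)h\le n$, and so $D<3\rho\le d$.

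By (3) with $r=d$, a party from which $p$ has no valid vote at the end of the epoch is not a vertex of $G_p$. ∎
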